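\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Stability of a Trapped Plasma]{Global Stability of Thermal Equilibria for the Vlasov-Poisson-Landau System in a Trap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
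A plasma with one sign of charge can be held in thermal equilibrium by static external fields. In this paper, we prove that these equilibria are nonlinearly asymptotically stable for the Vlasov-Poisson-Landau (VPL) system with Coulomb collisions in $\R^3$. The total charge is arbitrary, a constant magnetic field is allowed, and the confining potential need not be harmonic, symmetric or convex. The ideal Penning trap is included, and there we find the optimal exponent of algebraic relaxation. The proof is based on a time-energy weight, which compensates for the exponential vanishing of the collision frequency at spatial infinity, and on a Liouville theorem for the linearized system.
\end{abstract}

\maketitle

\section{Introduction}
A cloud of identical charged particles, held by external fields and undergoing Coulomb collisions, is modelled by the Vlasov-Poisson-Landau (VPL) system. For $z=(x,v)\in\R^3\times\R^3$, it reads
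\begin{equation}\label{vpl}
\partial_tF+v\cdot\nabla_xF+(v\times B-\nabla V-\nabla\phi_F)\cdot\nabla_vF=Q(F,F),\qquad
\phi_F=\frac{q}{4\pi|x|}*\rho_F,\qquad \rho_F=\int F\dd v.
\end{equation}
Here $V(x)$ is the external potential, $B\in\R^3$ is a constant magnetic field, and $q\ge0$ is the coupling constant. The Landau collision operator is
\begin{align*}
Q(F_1,F_2)&=\nabla_v\cdot\big(A[F_1]\nabla_vF_2-F_2\dv_vA[F_1]\big)=A[F_1]:\nabla_v^2F_2+8\pi F_1F_2,\\
A[F]&=a*_vF,\qquad a(v)=\frac1{|v|}\Big(I-\frac{v\otimes v}{|v|^2}\Big).
\end{align*}
For confining $V$ and each value of the total mass, there is a unique \emph{thermal equilibrium} \cite{Dol},
\begin{equation}\label{M}
M=me^{-H},\qquad H=\tfrac12|v|^2+\Phi(x),\qquad\Phi=V+\phi_M,\qquad m>0 .
\end{equation}

The main physical example is the ideal Penning trap \cite{DO}. Its magnetic field is $\omega_ce_3$ and its potential is the saddle $\frac14\omega_z^2(2x_3^2-|x_\perp|^2)$, where $x_\perp=(x_1,x_2)$ and $\omega_c>\sqrt2\,\omega_z>0$. Let $\omega_-<\omega_+$ be the roots of $s^2-\omega_cs+\omega_z^2/2$, and let $\omega\in(\omega_-,\omega_+)$. We pass to a rotating frame by $(x,v)\mapsto(R_{\omega t}x,R_{\omega t}(v+\omega e_3\times x))$, where $R_{\omega t}$ is the rotation about $e_3$ by the angle $\omega t$. This preserves $Q$ and the Poisson equation, and it leads to \eqref{vpl} with
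\begin{equation}\label{pen}
V=1+\tfrac k2|x_\perp|^2+\tfrac12\omega_z^2x_3^2,\qquad k=(\omega_+-\omega)(\omega-\omega_-),\qquad B=(\omega_c-2\omega)e_3 .
\end{equation}
In the laboratory, \eqref{M} is then a rigidly rotating cloud.

Writing $F=M+g$, we put \eqref{vpl} in the form
\begin{equation}\label{g}
\cP g-8\pi g^2=\cK g,
\end{equation}
where
\begin{gather*}
\cP=\partial_t+\T-\nabla\phi_g\cdot\nabla_v-A[F]:\nabla_v^2,\qquad
\T=v\cdot\nabla_x+(v\times B-\nabla\Phi)\cdot\nabla_v,\\
\cK g=A[g]:\nabla_v^2M+16\pi Mg-v\cdot\nabla\phi_g\,M .
\end{gather*}
Note that $\T H=0$ and $\cP F=8\pi F^2$.

The stability of spatially homogeneous Maxwellians for the VPL system is well understood. It was proved by Guo \cite{Guo12} in a periodic box, by Strain and Zhu \cite{SZ} in the whole space, and by Dong, Guo and Ouyang \cite{DGO} in bounded domains with specular reflection. In these works the plasma is neutral at equilibrium, and the collision frequency does not degenerate in $x$.

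For confined systems, less is known. Bouchut and Dolbeault \cite{BD} and H\'erau and Thomann \cite{HT} proved convergence to equilibrium when $Q$ is replaced by the linear Fokker-Planck operator. Linear equations with all five collision invariants were studied by Duan and Li \cite{DL} and by Carrapatoso et al.\ \cite{CDH}. Their collision operators do not depend on $x$, and \cite{CDH} points out that the nonlinear problem has further difficulties. Cao, He and Ji \cite{CHJ} proved nonlinear stability of Maxwellians, including time-periodic ones, for the Landau equation with the isotropic harmonic potential and $q=0$, $B=0$. Recently, He, Ji and Li \cite{HJL} studied the linear stability of the Boltzmann equation with radial anharmonic potentials. Relaxation to \eqref{M} is a basic premise in the physics of non-neutral plasmas \cite{DO}. To our knowledge, it has not been proved for \eqref{vpl} with any $q>0$, nor with any anharmonic $V$.

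The aim of this paper is to prove it near equilibrium. We first fix the assumptions on the trap.
\begin{itemize}
\item[(V1)] $V\in C^\infty(\R^3)$, $V\ge1$, $V\to\infty$ at infinity, $|\nabla V|+|\nabla^2V|\le CV$, and each derivative of $V$ grows at most polynomially.
\item[(V2)] $x\cdot\nabla V\ge\kappa V-C$ and $|x\times B|^2\le2\ell^2V+C$, for some $\kappa>0$ and $\ell\ge0$.
\item[(V3)] If $q>0$, no linear combination of $V$, $\partial_iV$, $x_j\partial_iV$ and polynomials is asymptotic to $1/|x|$ at infinity.
\end{itemize}
They hold for every smooth $V\ge1$ which, outside a compact set, is a constant plus a positive homogeneous function of degree $\kappa>0$, with $\kappa\ge2$ if $B\neq0$. They imply $V\ge c|x|^\kappa$. We define
\[
\sigma_0=\frac1{1+s_0^2}\in(0,1),\qquad\text{where } s_0>0,\quad s_0^2+\ell s_0=\frac\kappa2 .
\]
Thus $\sigma_0=2/(2+\kappa)$ when $B=0$. For \eqref{pen} we take $\kappa=2$ and $\ell=|B|/\sqrt k$, which gives
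\begin{equation}\label{sigpen}
\sigma_0=\frac{\max\{\omega_+-\omega,\ \omega-\omega_-\}}{\omega_+-\omega_-}.
\end{equation}

Next we describe the conservation laws. Let $\T_0=v\cdot\nabla_x+(v\times B-\nabla V)\cdot\nabla_v$. Let $\cV$ be the space of functions $(\mathbf r\times x+\mathbf d)\cdot v+p(x)$, where $\mathbf r,\mathbf d\in\R^3$ and $p$ is a polynomial of degree at most two. If $q=0$, we add $H$ and $x\cdot v$ to this space. Let $\cI$ be the largest $\T_0$-invariant subspace of $\cV$. It contains the constants, and it accounts for the angular momentum and the motion of the center of mass when these obey closed equations. We say that $F_0$ \emph{has the invariants of $M$} if
\begin{equation}\label{inv}
\int\varphi\,(F_0-M)\dd z=0\ \ (\varphi\in\cI),\qquad \cE(F_0)=\cE(M),\qquad \cE(F):=\int\Big(\frac{|v|^2}2+V+\frac{\phi_F}2\Big)F\dd z .
\end{equation}

A \emph{solution} on a time interval $I$ is a positive function $F\in C(I\times\R^6)$ with $\nabla_vF\in L^2_{\rm loc}(I\times\R^6)$, which satisfies \eqref{vpl} in distributions and obeys some bound $F\le Ce^{-cH}$, $c>0$, on each compact subinterval. We use the norms
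\[
|g|_\alpha=\sup_ze^{\alpha H}|g|,\qquad[g]=\sup_z\la x\ra^4\la v\ra^6|g| .
\]
We write $X\lesssim Y$ for $X\le CY$, and $X\sim Y$ for $X\lesssim Y\lesssim X$. Note that $[g]\lesssim|g|_\alpha$ for each $\alpha>0$.

Our main results are the following.

\begin{theorem}\label{T1}
Assume {\rm(V1)--(V3)}, and let $M$ be a thermal equilibrium of any mass. Let $\sigma_0<\beta<1$ and $1<\lambda<\beta/\sigma_0$. There exist $\varepsilon_0,\alpha,C>0$ such that the following holds for every positive continuous $F_0$ which satisfies \eqref{inv} and $|F_0-M|_\beta\le\varepsilon\le\varepsilon_0$.
\begin{itemize}
\item[(i)] The system \eqref{vpl} has a solution on $[0,\infty)$ with datum $F_0$. Every solution with this datum satisfies
\begin{equation}\label{decay}
|F(t)-M|_\alpha\le C\varepsilon(1+t)^{-\lambda}.
\end{equation}
\item[(ii)] If also $|F_0-M|\le\varepsilon M$, then $|F(t)-M|\le C\varepsilon M$ for all $t\ge0$.
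\item[(iii)] If $\log(F_0/M)$ is bounded and Lipschitz, the solution is unique. Moreover $\nabla_vF$, $\nabla_v^2F$ and $(\partial_t+v\cdot\nabla_x)F$ are continuous for $t>0$.
\end{itemize}
\end{theorem}

In the Penning trap we can remove \eqref{inv} and show that the exponent $\beta/\sigma_0$ is optimal.

\begin{theorem}\label{T2}
Let $q>0$, let $V,B,\sigma_0$ be given by \eqref{pen} and \eqref{sigpen}, and let $M,\beta,\lambda$ be as above. Let $F_0$ be positive and continuous, with $|F_0-M|_\beta\le\varepsilon$ and $\varepsilon$ sufficiently small.
\begin{itemize}
\item[(i)] If $\omega_c^2\ne6\omega_z^2$, a global solution exists, and every solution satisfies
\[
\|F(t,\cdot+Z(t))-M_*\|_{L^1\cap L^\infty}\le C\varepsilon(1+t)^{-\lambda}.
\]
Here $Z(t)=\int zF\dd z/\int F\dd z$ moves like a single particle in the external fields. The limit $M_*$ is a rigidly rotating thermal equilibrium whose mass, temperature and rotation frequency differ from those of $M$ by $O(\varepsilon)$.
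\item[(ii)] If \eqref{inv} holds and $F_0\ge c_0e^{-\beta H}$ for some $c_0>0$, then $t^{\lambda'}\|F(t)-M\|_{L^\infty}\to\infty$ for every $\lambda'>\beta/\sigma_0$.
\end{itemize}
\end{theorem}

Data as in Theorem \ref{T2}(ii) are obtained by adding to $M+c_0e^{-\beta H}$ a compactly supported correction of size $O(c_0)$. No derivative of $F_0$ is required to be small in either theorem. We do not prove uniqueness outside the class in Theorem \ref{T1}(iii), and our $\varepsilon_0$ is not explicit.

We now explain the main ideas.

$\bullet$ The collision frequency $\nu:=\tr A[M]\sim e^{-\Phi}\la v\ra^{-1}$ is exponentially small in the outer part of the cloud, and it cannot control the nonlinear terms there. Li and Wang \cite{LW} met a collision frequency without lower bound in the Vlasov-Poisson-Boltzmann system with soft potentials. They used in their $L^\infty$ estimates the weight $\exp\{\vartheta(1+(1+t)^{-\theta})|v|^2\}$, of a type going back to Duan, Yang and Zhao \cite{DYZ}. Its time derivative adds a positive term to the collision frequency. This idea is our starting point. We take
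\begin{equation}\label{w}
w=\exp\big\{\widetilde\vartheta(t)H+\eta\,(x\cdot v)e^{-\sigma H}\big\}\,\big(1+\tau te^{-\sigma H}\big)^\lambda,\qquad
\widetilde\vartheta(t)=\beta-\alpha+\frac{\alpha}{(1+t)^{\lambda-1}},
\end{equation}
with $\sigma>\sigma_0$, and obtain a modified collision frequency
\begin{equation}\label{nutilde}
\widetilde\nu\gtrsim e^{-\sigma H}+\frac{H}{(1+t)^\lambda}.
\end{equation}
The first term comes from the virial identity: every orbit of large energy $H$ visits the region $\Phi\le\sigma H$. A weight-transfer lemma serves a related purpose in \cite{CHJ}. Since $\sigma<1$, this term yields integrable decay, and then the second term absorbs all the nonlinear terms. We use $w^{-1}$ as a barrier. Gaussian barriers for the Landau equation appear in \cite{CSS}.

$\bullet$ The operator $\cK$ is not small. As in the $L^2$--$L^\infty$ method \cite{Guo10,KGH}, it must be controlled by the entropy. However, an oscillating field can resonate with almost collisionless orbits, so the limit solutions that arise in a compactness argument need not lie in $L^2(M^{-1})$. We reduce to time-periodic solutions by spectral localization, in the spirit of Beurling \cite{Beu}. For these, the possibly infinite entropy cancels over a period.

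$\bullet$ For uniqueness we follow the Schauder approach of \cite{HST}, on cylinders adapted to the degenerate diffusion. The resulting estimate loses one power of $H$, which a time-dependent exponent absorbs again.

Section 2 collects basic lemmas, and Section 3 contains the weighted estimates. In Section 4 we study approximate solutions and prove uniqueness. Theorem \ref{T1} is proved in Section 5, and Theorem \ref{T2} in Section 6.

\section{Preliminary}
By (V1), (V2) and elliptic regularity, $\rho_M$ is a Schwartz function. Hence $\phi_M\ge0$ is bounded with all its derivatives, $|\nabla\phi_M|\lesssim\la x\ra^{-2}$, and $|x|\phi_M$ has a positive limit at infinity if $q>0$.

\begin{lemma}\label{coef}
We have
\begin{gather}
|A[g]|+|A[g]v|+|A[g]v\cdot v|+|\nabla_vA[g]|+|\phi_g|+|\nabla\phi_g|\lesssim[g],\label{c1}\\
|Q(g,M)|\lesssim[g]M,\qquad|\cK g|\lesssim[g]\la v\ra M,\qquad |A[M]|+|A[M]v|\lesssim\nu,\label{c2}\\
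Q(M,Mf)=\nabla_v\cdot(MA[M]\nabla_vf),\qquad\nabla_v\cdot(A[M]v)=\nu-A[M]v\cdot v=8\pi M.\label{c3}
\end{gather}
The field $\nabla\phi_g$ is log-Lipschitz with constant $C[g]$. For each $c>0$,
\begin{equation}\label{c4}
A[e^{-c|\cdot|^2}](v)\,\xi\cdot\xi\sim\la v\ra^{-3}\big(|\xi|^2+|v\times\xi|^2\big).
\end{equation}
\end{lemma}
\begin{proof}
The bounds for $A$ follow from $a(v-u)v=a(v-u)u$, and those for $\phi_g$ from $\rho_g\in L^1\cap L^\infty$. The same identity for $a$ gives $\dv_vA[M]=-A[M]v$. Together with $\partial_{ij}a_{ij}=-8\pi\delta_0$, this proves \eqref{c3}. The equivalence \eqref{c4} is the classical eigenvalue estimate of \cite{DeL}.
\end{proof}

\begin{lemma}\label{cons}
Let $F=M+g$ be a solution and $j_g=\int vg\dd v$. Then
\begin{equation}\label{cont}
\partial_t\rho_g+\dv j_g=0,\qquad|\partial_t\phi_g|\lesssim[g],\qquad\frac12\frac{\dd}{\dd t}\int\rho_g\phi_g\dd x=\int g\,v\cdot\nabla\phi_g\dd z .
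\end{equation}
If $F_0$ satisfies \eqref{inv}, then at all times
\begin{equation}\label{invt}
\int\varphi g\dd z=0\quad(\varphi\in\cI),\qquad\int Hg\dd z=-\frac12\int\rho_g\phi_g\dd x .
\end{equation}
\end{lemma}
\begin{proof}
We have $\int\varphi Q(F,F)\dd v=\int F(A[F]:\nabla_v^2\varphi+2\dv_vA[F]\cdot\nabla_v\varphi)\dd v$, so test functions of polynomial growth are allowed. By symmetrization, the integral vanishes for $\varphi=1,v,|v|^2$. This gives \eqref{cont} and the conservation of $\cE$. The self-consistent field exerts no total force or torque. Thus $\frac{\dd}{\dd t}\int\varphi F=\int(\T_0\varphi)F$ for $\varphi\in\cV$, and the same holds for $M$. The moments of $g$ against $\cI$ therefore solve a homogeneous linear system of ordinary differential equations.
\end{proof}

We next consider linear equations
\begin{equation}\label{kfp}
(\partial_t+v\cdot\nabla_x)u=A:\nabla_v^2u+E\cdot\nabla_vu+S .
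\end{equation}
Here $A$ is symmetric and locally uniformly positive definite, and $A,\nabla_vA,E,S$ are locally bounded. The second order term means $\nabla_v\cdot(A\nabla_vu)-\dv_vA\cdot\nabla_vu$. Solutions are continuous, with $\nabla_vu\in L^2_{\rm loc}$. Mollification in $(t,x)$ commutes with $\partial_t+v\cdot\nabla_x$ and $\nabla_v$, which justifies energy identities with compactly supported multipliers.

\begin{lemma}\label{comp}
Let $u\in C([t_0,t_1]\times\R^6)$ solve \eqref{kfp} for $t>t_0$, with $S\le Ku$ on $\{u>0\}$ for a constant $K\geq0$. If $u(t_0)\le0$ and $\limsup_{|z|\to\infty}u\le0$ uniformly in $t$, then $u\le0$.
\end{lemma}
\begin{proof}
For $\delta>0$, the function $u_\delta=(u-\delta e^{Kt})_+$ has compact support in $(t_0,t_1]\times\R^6$. We test with $u_\delta$ and absorb the first order terms by ellipticity on this support. This gives $\frac{\dd}{\dd t}\|u_\delta\|_{L^2}^2\le C_\delta\|u_\delta\|_{L^2}^2$, so $u_\delta=0$.
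\end{proof}

Let $\cQ=(-1,0]\times B_1\times B_1$. We write $\mathcal C^\gamma=L^\infty_tC_{x,v}^{\gamma/3,\gamma}$ for the bounded functions which are H\"older continuous, uniformly in $t$, with exponent $\gamma/3$ in $x$ and $\gamma$ in $v$.

\begin{lemma}\label{reg}
Let $u$ solve \eqref{kfp} in $\cQ$, with $K^{-1}I\le A\le KI$, and let $\cQ'\subset\cQ$ be compact.
\begin{itemize}
\item[(a)] {\rm(\cite{GIMV} and the Caccioppoli inequality.)} If $|\dv_vA|+|E|\le K$, then for some $\gamma=\gamma(K)>0$,
\[
\|u\|_{C^\gamma(\cQ')}+\|\nabla_vu\|_{L^2(\cQ')}\le C\big(\|u\|_{L^\infty(\cQ)}+\|S\|_{L^\infty(\cQ)}\big).
\]
\item[(b)] {\rm(\cite{DY}; see also \cite{HW}.)} Let $0<\gamma<1$. If $\|(A,E)\|_{\mathcal C^\gamma(\cQ)}\le K$ and $u,\nabla_vu,\nabla_v^2u\in\mathcal C^\gamma(\cQ)$, then
\[
\|(\nabla_vu,\nabla_v^2u)\|_{\mathcal C^\gamma(\cQ')}\le C\big(\|u\|_{L^\infty(\cQ)}+\|S\|_{\mathcal C^\gamma(\cQ)}\big).
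\]
\end{itemize}
The constants depend only on $K$, $\gamma$ and $\cQ'$.
\end{lemma}

\section{Some a priori Estimates}
From now on we fix
\[
\sigma_0<\sigma<\beta/\lambda,\qquad\alpha=\tfrac12(\beta-\lambda\sigma),\qquad\zeta=(x\cdot v)e^{-\sigma H}.
\]
Then $\alpha+\sigma<1$, and $\zeta$, $\nabla_v\zeta$, $\nabla_v^2\zeta$ are bounded.

\begin{lemma}\label{bar}
There is $\eta>0$ such that, for every convex $\psi\in C^2$ with $\alpha/2\le\psi'\le\beta$, the function $G=e^{-\psi(H)-\eta\zeta}$ satisfies
\[
(\T-A[M]:\nabla_v^2)G\ge\eta e^{-\sigma H}G .
\]
\end{lemma}
\begin{proof}
We first claim that
\begin{equation}\label{vir}
\T\zeta+e^{-\sigma H}\le C\nu .
\end{equation}
By (V2),
\[
e^{\sigma H}\T\zeta=|v|^2+x\cdot(v\times B)-x\cdot\nabla\Phi\le|v|^2+|v|(2\ell^2\Phi+C)^{1/2}-\kappa\Phi+C .
\]
Fix $\sigma'\in(\sigma_0,\sigma)$. If $\Phi\ge\sigma'H$, then $|v|\le s\sqrt{2\Phi}$ with $s^2=1/\sigma'-1<s_0^2$. The right-hand side is then at most $(2s^2+2\ell s-\kappa)\Phi+C\sqrt\Phi$, which is below $-1$ for large $H$. If $\Phi\le\sigma'H$, or if $H$ is bounded, then $He^{-\sigma H}\lesssim\nu$. This proves \eqref{vir}.

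By \eqref{c2}, \eqref{vir} and $0\le A[M]v\cdot v\le\nu$, we have for $\eta\le1$
\begin{align*}
G^{-1}(\T-A[M]:\nabla_v^2)G&=-\eta\T\zeta+\psi'\nu+(\psi''-\psi'^2)A[M]v\cdot v+O(\eta\nu)\\
&\ge\eta e^{-\sigma H}+\big(\psi'(1-\psi')-C\eta\big)\nu .
\end{align*}
It remains to take $\eta$ small.
\end{proof}

We fix this $\eta$, set $\tau=\eta/(2\lambda)$, and define $w$ by \eqref{w}. Then
\begin{equation}\label{wb}
(1+t)^\lambda e^{\alpha H}\lesssim w\lesssim e^{\beta H}(1+te^{-\sigma H})^\lambda .
\end{equation}

\begin{proposition}\label{P1}
There are $\delta_0,C_1>0$, independent of $T$, with the following property. Let $F=M+g$ be a solution on $[0,T]$ with $|g(0)|_\beta\le\varepsilon$ and
\[
\cN(T):=\sup_{0\le t\le T}(1+t)^\lambda[g(t)]\le\delta_0 .
\]
Then, for $0\le t\le T$,
\begin{equation}\label{P1e}
(1+t)^\lambda|g(t)|_\alpha\le C_1\big(\varepsilon+\cN(T)\big),\qquad\cN(t)\le C_1\varepsilon e^{C_1t}.
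\end{equation}
\end{proposition}
\begin{proof}
Write $\log w=\psi(t,H)+\eta\zeta$. The derivatives of $\psi$ in $H$ satisfy $\alpha\le\psi'\le\beta$ and $0\le\psi''\le\lambda$. Moreover,
\[
-\partial_t\psi\ge\alpha(\lambda-1)(1+t)^{-\lambda}H-\tfrac\eta2e^{-\sigma H}.
\]
Define $\widetilde\nu=w(\cP-8\pi g)w^{-1}$. By \eqref{c1}, the terms of $\widetilde\nu$ which contain $A[g]$, $\nabla\phi_g$ or $g$ are bounded by $C[g]\la v\ra\le C\delta_0(1+t)^{-\lambda}H$. Lemma \ref{bar} now gives \eqref{nutilde} for small $\delta_0$.

By \eqref{c2}, \eqref{wb}, $\beta<1$ and $\lambda>1$,
\begin{equation}\label{src}
w|\cK g|\lesssim[g](1+te^{-\sigma H})^\lambda\lesssim\cN(T)\big((1+t)^{-\lambda}+e^{-\sigma H}\big)\lesssim\cN(T)\,\widetilde\nu .
\end{equation}
Hence $C(\varepsilon+\cN(T))w^{-1}$ is a supersolution for \eqref{g}, viewed as a linear equation with operator $\cP-8\pi g$ and source $\pm\cK g$. By Lemma \ref{comp} it dominates $|g|$, which proves the first estimate.

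By the first inequality in \eqref{src} and $\widetilde\nu\ge0$, another supersolution is
\[
C\Big(\varepsilon+\int_0^t(1+s)^\lambda[g(s)]\dd s\Big)w^{-1}.
\]
Gronwall's inequality then gives the second estimate.
\end{proof}

The next estimate needs no smallness. It uses the factor $e^{\phi}$ of Guo \cite{Guo12}.

\begin{proposition}\label{P2}
Every solution satisfies
\[
\Big\|\log\frac{F(t)}M\Big\|_{L^\infty}\le\Big\|\log\frac{F_0}M\Big\|_{L^\infty}+C\sup_{s\le t}[g(s)]+C\int_0^t[g(s)]\dd s .
\]
\end{proposition}
\begin{proof}
Let $G=Me^{-\phi_g}$. Since $Q(M,M)=0$, \eqref{c2} and \eqref{cont} give
\[
(\cP-8\pi F)G=-\big(\partial_t\phi_g+Q(g,M)/M\big)G=O([g])\,G .
\]
On the other hand, $(\cP-8\pi F)F=0$. We compare $F$ with constant multiples of $G\exp(\pm C\int_0^t[g]\dd s)$ by Lemma \ref{comp}.
\end{proof}

\section{Approximate Solutions and Uniqueness}
Let $F_0$ be positive and continuous, with $|F_0|_\beta<\infty$. Choose $F_{0,n}\in C_c^\infty(\R^6)$ with $0\le F_{0,n}\le F_0$ and $F_{0,n}\to F_0$ locally uniformly. Let $\chi_n=\chi(H/n)$, where $0\le\chi\le1$ is a smooth compactly supported function equal to $1$ on $[0,1]$. Let $\varrho_n(t,z)\ge0$ be a mollifier supported in $\{1/n\le t\le2/n,\ |z|\le1/n\}$.

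Given a smooth $G_n\ge0$ with compact support in $z$, we solve
\begin{equation}\label{app}
\partial_tF_n+\chi_n\T F_n-\nabla\phi_{G_n-M}\cdot\nabla_vF_n=\Big(A[G_n]+\frac In\Big):\nabla_v^2F_n+8\pi G_nF_n,\qquad F_n(0)=F_{0,n}.
\end{equation}
The coefficients and the square root of the diffusion matrix are smooth, and bounded with all derivatives on finite time intervals. So the Feynman-Kac formula gives a smooth bounded solution $F_n\ge0$, and the classical maximum principle applies.

\begin{lemma}\label{LA}
Suppose that $[G_n(t)]\le K$ on $[0,T_n]$, where $T_n\le T$. Then the following holds on $[0,T_n]$, uniformly in $n$.
\begin{itemize}
\item[(a)] $F_n\le Ce^{-cH}$. On each compact set, $F_n$ is bounded below by a positive constant for large $n$.
\item[(b)] If $G_n$ also has this lower bound property, then on each compact set the $F_n$ are equicontinuous, and $\nabla_vF_n$ is bounded in $L^2$.
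\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{c1}, for $L=L(K)$ large, $|F_0|_\beta\exp(Lt-\beta e^{-Lt}H)$ is a supersolution of \eqref{app}. For any $R>1$, the function $R-e^{Lt}H$ is a subsolution of \eqref{app} without its last term, which is nonnegative. A small positive multiple of $R-H$ lies below $F_{0,n}$ for large $n$. This proves (a).

In case (b), $A[G_n]$ is locally uniformly elliptic. The gradient bound is the Caccioppoli inequality, and equicontinuity for $t>0$ follows from Lemma \ref{reg}(a). At a point $(0,z_0)$ we use the barriers $F_0(z_0)\pm(\delta+C_\delta|z-z_0|^2+C_\delta't)$ on $B_1(z_0)$.
\end{proof}

\begin{proposition}\label{P3}
Let $F$ be a solution on $[0,T]$, and let $\log(F_0/M)$ be bounded and Lipschitz. Then $F$ has the regularity stated in Theorem \ref{T1}{\rm(iii)}, and
\begin{equation}\label{der}
|\nabla_v^2F|+e^{\Phi/2}|\nabla_vF|\le C\,(t^{-1/2}+H)\,e^{-|v|^2/4},
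\end{equation}
where $C$ may depend on $F$ and $T$.
\end{proposition}
\begin{proof}
By Proposition \ref{P2}, $f=F/M\sim1$. This function solves
\begin{equation}\label{feq}
\partial_tf+v\cdot\nabla_xf+(E_0+2A[F]v)\cdot\nabla_vf-A[F]:\nabla_v^2f=c_Ff,
\end{equation}
where
\[
E_0=v\times B-\nabla\Phi-\nabla\phi_g,\qquad c_F=A[F]:(v\otimes v-I)+8\pi F-v\cdot\nabla\phi_g=O(\la v\ra).
\]
Let $f_0^\delta$ be the mollification of $f_0=F_0/M$ at scale $\delta$. The operator on the left of \eqref{feq} maps $f-f_0^\delta$ to $O(H+1/\delta)$, and it maps $H$ to $O(H)$. Lemma \ref{comp} gives $|f-f_0^\delta|\le C(\delta+t/\delta+(t+\delta^2)e^{Ct}H)$. Hence
\begin{equation}\label{init}
|f(t,z)-f_0(z)|\lesssim\sqrt t+tH .
\end{equation}

\emph{Step 1. Rescaling.} Fix $(t_0,z_0)$ with $t_0>0$. For a small constant $c_*>0$, put
\[
H_0=H(z_0),\qquad\Lambda=A[M](z_0)^{1/2},\qquad r^2=\min\Big\{\frac{t_0}2,\frac{c_*}{\la v_0\ra H_0}\Big\}.
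\]
By \eqref{c4}, $|\Lambda|\sim e^{-\Phi(x_0)/2}\la v_0\ra^{-1/2}$ and $|\Lambda^{-1}|\sim e^{\Phi(x_0)/2}\la v_0\ra^{3/2}$. Let $(X,U)$ solve $\dot X=U$, $\dot U=E_0(t,X,U)$, with value $z_0$ at $t_0$. For $(s,y,\xi)\in\cQ$, set
\[
\widetilde f(s,y,\xi)=f(t,x,v),\qquad t=t_0+r^2s,\quad x=X(t)+r^3\Lambda y,\quad v=U(t)+r\Lambda\xi .
\]
Since $|E_0|+|\nabla\Phi|\lesssim H$, on $\cQ$ we have $|v-v_0|+|\Phi(x)-\Phi(x_0)|\le1$ and $|z-z_0|\lesssim r+r^2H_0$. The function $\widetilde f$ solves \eqref{kfp} with
\[
\widetilde A=\Lambda^{-1}A[F]\Lambda^{-1},\qquad\widetilde E=r\Lambda^{-1}(\dot U-E_0)-2r\widetilde A\Lambda v,\qquad\widetilde S=r^2c_F\widetilde f .
\]
By \eqref{c4}, $\widetilde A\sim I$ and $|\Lambda v|\lesssim1$. The vector $\dv_\xi\widetilde A=r\Lambda^{-1}\dv_vA[F]$ is bounded, because $|\dv_vA[F]|\lesssim e^{-\Phi}\la v\ra^{-2}$.

The first term of $\widetilde E$ vanishes at $y=\xi=0$. By (V1) and the log-Lipschitz bound for $\nabla\phi_g$, its $C^{1/2}_{y,\xi}$ norm is at most
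\[
Cr^2\la v_0\ra+Cr^4\la v_0\ra(H_0+|\log r|)\le C .
\]
Lemma \ref{reg}(a) and the boundedness of $f$ now give $\gamma\in(0,\frac12]$, independent of $(t_0,z_0)$, such that
\begin{equation}\label{hol}
|f(t_0,z)-f(t_0,z_0)|\lesssim\big(r^{-3}|\Lambda^{-1}(x-x_0)|+r^{-1}|\Lambda^{-1}(v-v_0)|\big)^\gamma\qquad(z\in\R^6).
\end{equation}

\emph{Step 2. Regularity of the coefficients.} Let $(t,x,v)$ and $(t,x',v')$ correspond to two points of $\cQ$ at distance $d$. For $u\in\R^3$, the parameters $r_u,\Lambda_u$ of the base point $(t,x,u)$ satisfy $r/r_u\lesssim\la u\ra^{3/2}$ and $|\Lambda_u^{-1}||\Lambda|\lesssim\la u\ra^{3/2}$. So \eqref{hol} gives $|f(t,x,u)-f(t,x',u+v'-v)|\lesssim\la u\ra^6d^\gamma$. Therefore
\begin{equation}\label{hol2}
|F(t,x,u)-F(t,x',u+v'-v)|\lesssim d^\gamma e^{-\Phi(x_0)}e^{-|u|^2/4}.
\end{equation}
We integrate against $a(v-u)$ and use \eqref{c4}. This shows that $\widetilde A$ is bounded in $\mathcal C^\gamma(\cQ)$, uniformly in the base point. The same then holds for $\widetilde E$. Since $A[F]:(v\otimes v-I)=\widetilde A:(\Lambda v\otimes\Lambda v-\Lambda^2)$, we also get $\|\widetilde S\|_{\mathcal C^\gamma(\cQ)}\lesssim r^2\la v_0\ra$.

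\emph{Step 3. Qualitative regularity.} Extend $F$ by $F_0$ to $t<0$, and take $G_n=\chi_n(\varrho_n*F)$ in \eqref{app}. By Lemma \ref{LA}, a subsequence of $F_n$ converges to a solution $\overline F$ of $\cP\overline F=8\pi F\overline F$ with datum $F_0$. Lemma \ref{comp} gives $\overline F=F$.

By \eqref{hol2} and Lemma \ref{reg}(a), the coefficients and the last term of \eqref{app} are uniformly H\"older continuous in $z$ on compact subsets of $(0,T]\times\R^6$. We apply Lemma \ref{reg}(b) to $F_n$ and let $n\to\infty$. Thus, on each such subset, $\nabla_vF$ and $\nabla_v^2F$ belong to $\mathcal C^{\gamma'}$ for some $\gamma'>0$. On the image of $\cQ$ we may take $\gamma'=\gamma$, after decreasing $\gamma$ once: for large $n$ the rescaled matrices $\Lambda^{-1}(A[G_n]+I/n)\Lambda^{-1}$ have ellipticity bounds independent of the base point, and bounded first order terms do not affect the H\"older exponent, as one sees by passing to smaller cylinders. By interpolation, $\nabla_vF$ and $\nabla_v^2F$ are continuous. By the equation, so is $(\partial_t+v\cdot\nabla_x)F$.

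\emph{Step 4. The estimate.} The oscillation of $\widetilde f$ on $\cQ$ is at most $Cr^2(t_0^{-1/2}+\la v_0\ra H_0)$. This follows from \eqref{init} if $r^2=t_0/2$, and from $f\lesssim1$ otherwise. Lemma \ref{reg}(b), applied to $\widetilde f-\widetilde f(0)$, gives
\[
|\nabla_v^jf(t_0,z_0)|\lesssim|\Lambda^{-1}|^j\big(t_0^{-1/2}+\la v_0\ra H_0\big),\qquad j=1,2 .
\]
Since $F=Mf$, this implies \eqref{der}.
\end{proof}

\begin{proposition}\label{P4}
If $\log(F_0/M)$ is bounded and Lipschitz, there is at most one solution on $[0,T]$ with datum $F_0$.
\end{proposition}
\begin{proof}
Let $h=F_1-F_2$ be the difference of two solutions, and let $\cP_1$ be the operator $\cP$ associated with $F_1$. Then $|h|\lesssim M$ by Proposition \ref{P2}, and
\[
\cP_1h=8\pi(F_1+F_2)h+A[h]:\nabla_v^2F_2+\nabla\phi_h\cdot\nabla_vF_2 .
\]
For $t\le1/(8L)$, put $\vartheta=\frac14-Lt$, $G=\exp(L\sqrt t-\vartheta H)$ and $N=\sup_{t,z}|h|/G<\infty$. We have $|A[h]|\lesssim Ne^{L\sqrt t-\vartheta\Phi}$ and $|\nabla\phi_h|\lesssim Ne^{L\sqrt t}$. So \eqref{der} and \eqref{c1} give
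\[
|\cP_1h|\le CN(t^{-1/2}+H)G,\qquad\cP_1G\ge\big(\tfrac L2t^{-1/2}+(L-C)H\big)G,
\]
with $C$ independent of $L$. For large $L$, Lemma \ref{comp} yields $|h|\le\frac12NG$, and hence $N=0$. We repeat the argument on successive intervals of length $1/(8L)$.
\end{proof}

\section{Global Existence and Algebraic Decay}
If $M+\delta g$ is a solution with the invariants of $M$, then $g$ satisfies
\begin{equation}\label{gd}
\begin{gathered}
\partial_tg+\T g-\delta\nabla\phi_g\cdot\nabla_vg-A[M+\delta g]:\nabla_v^2g-8\pi\delta g^2=\cK g,\\
\int\varphi g\dd z=0\quad(\varphi\in\cI),\qquad\int Hg\dd z=-\frac\delta2\int\rho_g\phi_g\dd x .
\end{gathered}
\end{equation}
For $I=(-\infty,0]$ or $I=\R$, let $\mathcal X(I)$ be the linear space of solutions of \eqref{gd} on $I$ with $\delta=0$ and $\sup_I|g|_\alpha<\infty$. Its elements satisfy \eqref{cont}.

\begin{lemma}\label{cpt}
Let $g_n$ solve \eqref{gd} with $0\le\delta_n\to0$ and $|g_n|_\alpha\le1$, on intervals which eventually contain each compact subset of $I$. Then a subsequence converges locally uniformly to some $g\in\mathcal X(I)$, and $[g_n(0)]\to[g(0)]$.
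\end{lemma}
\begin{proof}
On each compact set, $A[M+\delta_ng_n]$ is uniformly elliptic for large $n$, and the other terms are controlled by Lemma \ref{coef}. Lemma \ref{reg}(a) gives compactness. The bound $|g_n|\le e^{-\alpha H}$ lets us pass to the limit in the nonlocal terms, in the moments and in $[\,\cdot\,]$.
\end{proof}

\begin{proposition}\label{Liou}
$\mathcal X((-\infty,0])=\{0\}$.
\end{proposition}
\begin{proof}
\emph{Step 1. Control of the tails.} We claim that every $g\in\mathcal X(I)$ satisfies
\begin{equation}\label{tail}
|g(t)|_\alpha\le C\sup_{s\le t}[g(s)] .
\end{equation}
Let $N_1$ be the supremum on the right, and let $N_2=\sup_I|g|_\alpha$. By Lemma \ref{bar}, \eqref{c2} and $\alpha+\sigma<1$, the function
\[
G=Ce^{-\alpha H-\eta\zeta}\Big\{N_1+N_2\big(1+\tau(s-t_0)e^{-\sigma H}\big)^{-\alpha/2}\Big\}
\]
satisfies $(\partial_s+\T-A[M]:\nabla_v^2)G\ge|\cK g|$ for $t_0\le s\le t$. Also $G\ge|g|$ at $s=t_0$. We apply Lemma \ref{comp} and let $t_0\to-\infty$.

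\emph{Step 2. The entropy inequality.} Let $g\in\mathcal X(I)$. We consider two cases:
\begin{itemize}
\item[(A)] $g$ is periodic in time, and $J$ is one period;
\item[(B)] $|g(t)|_\alpha\lesssim e^{\mu t}$ for some $\mu>0$, and $J=(-\infty,t_2]$ with $t_2\le0$.
\end{itemize}
In this step and the next, write $f=g/M$ and $A=A[M]$. By \eqref{c3},
\[
\partial_tg+\T g=\nabla_v\cdot(MA\nabla_vf)+S,\qquad S=Q(g,M)-v\cdot\nabla\phi_gM .
\]
By \eqref{c2}, $|fS|\lesssim[g]\la v\ra|g|$, which is integrable on $J\times\R^6$.

Let $\chi$ be a Lipschitz function of $H$ with compact support, and let $h=\chi f\sqrt M$. Testing with $\chi^2f$ on $[t_1,t_2]$ gives
\begin{equation}\label{en}
\frac12\|h\|_{L^2}^2\Big|_{t_1}^{t_2}+\iint MA\nabla_v(\chi f)\cdot\nabla_v(\chi f)=\iint Mf^2A\nabla_v\chi\cdot\nabla_v\chi+\iint\chi^2fS .
\end{equation}
We have $\sqrt M\nabla_v(\chi f)=\nabla_vh+vh/2$. Expanding the square and using \eqref{c3}, we find
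\begin{equation}\label{hardy}
\int MA\nabla_v(\chi f)\cdot\nabla_v(\chi f)\dd v\ge\int\Big(\frac14Av\cdot v-4\pi M\Big)h^2\dd v .
\end{equation}
Now take
\[
\chi=\chi^R\min\{1,(R'-H)_+\},\qquad\chi^R=\exp\Big(-\frac{1-\alpha}2(H-R)_+\Big).
\]
Then $|h|\le C_R|g|_\alpha e^{-\alpha H/2}$. The boundary terms in \eqref{en} cancel in case (A), and the one at $t_1$ tends to zero as $t_1\to-\infty$ in case (B). We insert \eqref{hardy} and let $R'\to\infty$ by dominated convergence. This yields
\[
\frac{1-(1-\alpha)^2}4\int_J\!\int(Av\cdot v)(\chi^R)^2Mf^2\le\int_J\!\int\big(4\pi g^2+|fS|\big)<\infty .
\]
By monotone convergence, $(Av\cdot v)Mf^2$ is integrable on $J\times\R^6$. Hence the first term on the right of \eqref{en} tends to zero when $R'\to\infty$ and then $R\to\infty$.

By Fatou's lemma, $MA\nabla_vf\cdot\nabla_vf$ is integrable. Since $Q(g,M)=-\nabla_v\cdot\big(M\,a*(M\nabla_vf)\big)$, for almost every $(t,x)$ we have
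\begin{align*}
D&:=\int\big(MA\nabla_vf\cdot\nabla_vf-fQ(g,M)\big)\dd v\\
&\phantom{:}=\frac12\iint M(v)M(u)\big|a(v-u)^{1/2}\big(\nabla f(v)-\nabla f(u)\big)\big|^2\dd u\dd v\ge0 .
\end{align*}
We pass to the limit in \eqref{en}, using Fatou's lemma and \eqref{cont}. In case (A) we get $\int_J\int D\le0$. In case (B) we get
\[
\frac12\Big(\int Mf^2\dd z+\int\rho_g\phi_g\dd x\Big)(t_2)+\int_J\!\int D\dd x\dd t\le0 .
\]
Since $\int\rho_g\phi_g\dd x\ge0$, we conclude that $D=0$ in case (A), and that $g=0$ in case (B).

\emph{Step 3. Time-harmonic solutions vanish.} Let $g=\operatorname{Re}(e^{i\xi t}G(z))\in\mathcal X(\R)$ with $\xi\in\R$. By Step 2, $D=0$. By the classical description of the null space of the linearized Landau operator \cite{DeL},
\[
f=f_*(t,x)+\mathbf b(t,x)\cdot v+c(t,x)|v|^2/2 .
\]
The collision terms vanish, so $\partial_tf+\T f+v\cdot\nabla\phi_g=0$. Separating the powers of $v$ gives, in distributions,
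\begin{equation}\label{mac}
\nabla c=0,\qquad\nabla^{\rm sym}\mathbf b=-\tfrac12\dot c\,I,\qquad\dot{\mathbf b}+B\times\mathbf b+\nabla p=0,\qquad\dot f_*=\mathbf b\cdot\nabla\Phi,
\end{equation}
where $p=f_*-c\Phi+\phi_g$. Thus $\mathbf b=sx+\mathbf r\times x+\mathbf d$, where $s=-\dot c/2$, $\mathbf r$ and $\mathbf d$ depend only on $t$. Moreover $p$ is a polynomial in $x$ of degree at most two, and
\[
f+\phi_g=cH+\varphi,\qquad\varphi:=\mathbf b\cdot v+p .
\]

If $q=0$, then $f(t)\in\cV$ and $(\partial_t+\T_0)f=0$. The span of the functions $f(t)$ is therefore $\T_0$-invariant, so $f(t)\in\cI$.

Let $q>0$. We have $\partial_t\rho_g=-\dv(\rho_M\mathbf b)$ and $-\Delta(\mathbf b\cdot\nabla\phi_M+s\phi_M)=q\dv(\rho_M\mathbf b)$. Hence $\partial_t\phi_g=-\mathbf b\cdot\nabla\phi_M-s\phi_M$, and the last equation in \eqref{mac} becomes
\[
\dot p=\mathbf b\cdot\nabla V+2sV+s\phi_M .
\]
By (V3), $s=0$. Then $\varphi(t)\in\cV$ and $(\partial_t+\T_0)\varphi=0$, so $\varphi(t)\in\cI$.

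In both cases, the constraints in \eqref{gd} give
\[
\int Mf^2\dd z+\int\rho_g\phi_g\dd x=\int g\,(f+\phi_g)\dd z=0 .
\]
Therefore $g=0$.

\emph{Step 4. $\mathcal X(\R)=\{0\}$.} Here we allow complex values. Suppose that $g\in\mathcal X(\R)$ and $g(\cdot,z_0)\not\equiv0$. Let $\xi$ lie in the support of the Fourier transform of $g(\cdot,z_0)$. Choose Schwartz functions $k_n(t)$ whose Fourier transforms equal $1$ near $\xi$ and are supported in $[\xi-\frac1n,\xi+\frac1n]$. Then $g_n=k_n*_tg\neq0$. It belongs to $\mathcal X(\R)$, since the local $L^2$ bounds on $\nabla_vg$ from Lemma \ref{reg}(a) are uniform in time.

We normalize so that $\sup_t|g_n|_\alpha=1$. By \eqref{tail}, after a time translation, $[g_n(0)]\ge c>0$. Lemma \ref{cpt} gives a nonzero limit in $\mathcal X(\R)$. For each $z$, this limit is a bounded function of $t$ with Fourier support in $\{\xi\}$. So it has the form $e^{i\xi t}G(z)$, which contradicts Step 3.

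\emph{Step 5. Conclusion.} There is $L>0$ such that every $g\in\mathcal X((-\infty,0])$ satisfies
\[
\sup_{t\le-L}|g(t)|_\alpha\le\frac12\sup_{t\le0}|g(t)|_\alpha .
\]
Otherwise, \eqref{tail} would give $g_n$ with $\sup_t|g_n|_\alpha=1$ and times $t_n\to-\infty$ with $[g_n(t_n)]\ge c$. A subsequence of $g_n(t_n+\cdot)$ would converge to a nonzero element of $\mathcal X(\R)$, contrary to Step 4. By iteration, $g$ decays exponentially as $t\to-\infty$. Case (B) of Step 2 now gives $g=0$.
\end{proof}

\begin{proposition}\label{P5}
For each $\mu>0$ there are $T_1,\delta_1>0$ with the following property. If $F=M+g$ is a solution on $[t-T_1,t]$ which satisfies \eqref{invt} and $|g|_\alpha\le\delta\le\delta_1$ on that interval, then $[g(t)]\le\mu\delta$.
\end{proposition}
\begin{proof}
Otherwise we translate in time and divide by $\delta$. This gives solutions $g_n$ of \eqref{gd} on $[-n,0]$ with $\delta_n\to0$, $|g_n|_\alpha\le1$ and $[g_n(0)]>\mu$. That contradicts Lemma \ref{cpt} and Proposition \ref{Liou}.
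\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Step 1. Decay.} Take $T_1,\delta_1$ from Proposition \ref{P5} with $\mu=2^{-\lambda-1}/C_1$. Fix $\delta_2\le\delta_0$ with $2^{\lambda+1}C_1\delta_2\le\delta_1$. Let $F$ be a solution on $[0,T]$, and suppose that $\varepsilon$ and $\cN(T)$ are at most $\delta_2$. If $2T_1\le t\le T$, then \eqref{P1e} gives
\[
\sup_{[t-T_1,t]}|g|_\alpha\le2^\lambda C_1\big(\varepsilon+\cN(T)\big)(1+t)^{-\lambda}\le\delta_1 .
\]
So Proposition \ref{P5} gives $(1+t)^\lambda[g(t)]\le\frac12(\varepsilon+\cN(T))$. For $t\le2T_1$ we use the second estimate in \eqref{P1e}. Altogether $\cN(T)\le C_2\varepsilon$, with $C_2$ independent of $T$.

The function $\cN$ is continuous and $\cN(0)\lesssim\varepsilon$. For small $\varepsilon_0$, a continuity argument gives $\cN\le C_2\varepsilon$ as long as the solution exists. Now \eqref{P1e} gives \eqref{decay}.

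\emph{Step 2. Existence.} In \eqref{app} we take $G_n=\chi_n(\varrho_n*F_n)$, with $F_n=F_{0,n}$ for $t<0$. The function $G_n(t)$ depends only on $F_n$ up to time $t-1/n$. So $F_n$ is defined for all times, by solving linear problems on successive intervals of length $1/n$.

Let $T_n\in(0,\infty]$ be the first time at which $[F_n]=[M]+1$. Up to $T_n$, the norms $[G_n]$ are uniformly bounded, and $G_n$ inherits the local lower bounds of $F_n$. Thus both parts of Lemma \ref{LA} apply. Along a subsequence, $T_n\to T\in[0,\infty]$, and $F_n(\min\{t,T_n\})$ converges locally uniformly to a function $F$ with $F(0)=F_0$. For $t<T$ we also have $G_n\to F$. The nonlocal coefficients converge by dominated convergence, so $F$ is a solution.

If $T<\infty$, then $[F(T)]=[M]+1$. This is impossible, since $[F(T)-M]\lesssim\varepsilon$ by Step 1. Hence $T=\infty$, and (i) is proved.

Assertion (ii) follows from \eqref{decay} and Proposition \ref{P2}, because $\lambda>1$. Assertion (iii) follows from Propositions \ref{P3} and \ref{P4}.
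\end{proof}

\section{The Penning Trap}
In this section $V$ and $B=B_3e_3$ are given by \eqref{pen}. By uniqueness of the equilibrium, $\phi_M$ is even and axisymmetric.

\begin{proof}[Proof of Theorem \ref{T2}]
\emph{Step 1. The invariants.} Let $P=x_1v_2-x_2v_1+\frac12B_3|x_\perp|^2$. We claim that, if $\omega_c^2\ne6\omega_z^2$,
\begin{equation}\label{Ipen}
\cI=\operatorname{span}\{1,x_i,v_i,P\}.
\end{equation}
The right-hand side is $\T_0$-invariant. Conversely, every element of $\cI$ is the initial value of a solution $\varphi(t)=\mathbf b\cdot v+p\in\cV$ of $(\partial_t+\T_0)\varphi=0$, with $\mathbf b=\mathbf r\times x+\mathbf d$. A change of rotating frame preserves $\cV$ and maps $P$ to its counterpart in the new frame. So we may take $\omega=\omega_c/2$, that is, $B=0$.

Then $\dot{\mathbf b}=-\nabla p$, so $\mathbf r$ is constant and $p$ is affine. The quadratic part of $\dot p=\mathbf b\cdot\nabla V$ gives $(\mathbf r\times x)\cdot\nabla V=0$. In this frame $k=\omega_c^2/4-\omega_z^2/2\ne\omega_z^2$, so $\mathbf r$ is parallel to $e_3$. This proves \eqref{Ipen}.

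\emph{Step 2. The limit equilibrium.} The external force is linear in $z$. Hence $Z(t)$ is a single-particle trajectory, and $F(t,z+Z(t))$ solves \eqref{vpl} whenever $F$ does. Since $Z(0)=O(\varepsilon)$, we may assume $Z=0$, at the cost of an arbitrarily small decrease of $\beta$.

For $(\theta,\phi)\in\R^3\times C_0(\R^3)$ near $((m,1,0),\phi_M)$, let
\[
N_{\theta,\phi}=\theta_0\exp\big\{-\theta_1\big(\tfrac12|v|^2+V+\phi+\theta_2P\big)\big\}.
\]
Consider the $C^1$ map
\[
(\theta,\phi)\mapsto\Big(\int N_{\theta,\phi},\ \cE(N_{\theta,\phi}),\ \int PN_{\theta,\phi},\ \phi-\phi_{N_{\theta,\phi}}\Big).
\]
Its differential at the base point is the identity plus a compact operator. An element of the kernel produces a variation $g=M(\varphi-\phi_g)$, where $\varphi\in\operatorname{span}\{1,H,P\}$ and $g$ is orthogonal to $1,H,P$. Then $\int g^2/M+\int\rho_g\phi_g=0$, so $g=0$ and $\varphi=0$. The differential is therefore invertible.

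The inverse function theorem gives $M_*=N_{\theta,\phi}$ with $\phi=\phi_{M_*}$ and with the same mass, energy and $P$-moment as $F_0$. Its parameters differ from those of $M$ by $O(\varepsilon)$. We pass to the frame rotating with frequency $\omega+\theta_2$ and dilate $z$ by $\theta_1^{1/2}$. The dilation preserves $Q$ and the linear external force, and changes only $q$. In these variables $M_*$ has the form \eqref{M}, for a trap \eqref{pen} with parameters $(\omega,q,m)+O(\varepsilon)$. In particular it is even and axisymmetric. By \eqref{Ipen}, $F_0$ has the invariants of $M_*$. After another small decrease of $\beta$, we also have $|F_0-M_*|_\beta\lesssim\varepsilon$.

\emph{Step 3. Uniformity.} To prove (i), it remains to check that the constants in Theorem \ref{T1} are uniform for parameters near $(\omega,q,m)$. The constants of Section 3 are uniform. Indeed, $\sigma_0$ is continuous in $\omega$, and those proofs use only (V2), the bounds on $\phi_M$ and Lemma \ref{coef}.

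In the proof of Proposition \ref{P5}, we let the parameters depend on $n$ and converge to $(\omega,q,m)$. The coefficients of \eqref{gd} and the functions $1,x_i,v_i,P,H$ then converge locally uniformly, and the $g_n$ have a common Gaussian bound. So the limit in Lemma \ref{cpt} still belongs to the space $\mathcal X((-\infty,0])$ of $M$. Thus Proposition \ref{P5}, with the value of $\mu$ used in the proof of Theorem \ref{T1}, holds uniformly in a neighborhood of $(\omega,q,m)$. This proves (i).

\emph{Step 4. The lower bound.} Let $\varsigma$ be whichever of $\omega_\pm-\omega$ has the smaller modulus. Then $\varsigma^2-B_3\varsigma=k$ and $\sigma_0=k/(k+\varsigma^2)$. A direct computation shows that
\[
W=\tfrac12|v+\varsigma e_3\times x|^2+\tfrac12\omega_z^2x_3^2+\phi_M
\]
satisfies $\T W=0$. Fix a small $\delta>0$. For large $R$, put $Y=W/R+(H/R-1)^2$. On $\{Y<\delta^2\}$ we have $H=\frac12(k+\varsigma^2)|x_\perp|^2+O(\delta R)$, and therefore
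\[
H\le(1+\delta)R,\qquad\Phi\ge(\sigma_0-C\delta)R,\qquad|\nabla_vY|+|\nabla_v^2Y|\lesssim R^{-1/2}.
\]
Let $t_R=e^{(\sigma_0-C\delta)R}$. Since $\T Y=0$, Lemma \ref{coef} and \eqref{decay} give on this set
\[
|\cP Y|\le\mu(t):=CR^{-1/2}\big(t_R^{-1}+(1+t)^{-\lambda}\big).
\]
Define
\[
\underline F=c_0e^{-\beta(1+\delta)R}\Big(\delta^2-Y-\int_0^t\mu\dd s\Big).
\]
Then $\underline F(0)\le F_0$, and $\cP\underline F\le0\le\cP F$ wherever $\underline F>F$. By Lemma \ref{comp}, $F\ge\underline F$.

Choose a point with $x_3=0$, $v=-\varsigma e_3\times x$ and $H=R$. There $Y=O(1/R)$ and $M=me^{-R}$. Also $\int_0^{t_R}\mu\dd s=O(R^{-1/2})$. If $\beta(1+\delta)<1$, it follows that for all large $R$,
\[
\|F(t_R)-M\|_{L^\infty}\ge\tfrac14c_0\delta^2e^{-\beta(1+\delta)R}=\tfrac14c_0\delta^2\,t_R^{-\beta(1+\delta)/(\sigma_0-C\delta)} .
\]
Since $\delta$ can be taken arbitrarily small, (ii) follows.
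\end{proof}

\end{document}
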